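# Whether a random 3-manifold is Haken depends on the generating set

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every genus $g\ge2$ we construct two finite symmetric generating sets of the mapping class group. For the first, a Dunfield–Thurston random 3-manifold is non-Haken with probability tending to 1. For the second, it is Haken with probability tending to 1. We also show that, for $g\geq 3$ and every finite symmetric generating set of the Torelli group, a random homology sphere is Haken with probability tending to 1.

## 1. Introduction

Freedman, Howards and Wu [FHW] showed that an incompressible surface in the boundary of a 3-manifold can almost always be enlarged while staying incompressible. Their main device is twisting along a curve that is not parallel into the surface. We study the corresponding global question: does a typical closed 3-manifold contain an incompressible surface?

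Let $S$ be a closed oriented surface of genus $g\ge2$, with mapping class group $\mathrm{Mod}$. Fix two handlebodies bounded by $S$, with sets of meridians $\mathcal D_-$ and $\mathcal D_+$. Let $M(\varphi)$ be the closed manifold with a Heegaard splitting whose meridians are $\mathcal D_-$ and $\varphi\mathcal D_+$. Given a finite symmetric set $\mathcal A\subset\mathrm{Mod}$, put $w_n=s_1\cdots s_n$, where the $s_t$ are independent and uniform in $\mathcal A$. When $\mathcal A$ generates $\mathrm{Mod}$, the manifold $M(w_n)$ is the random 3-manifold of Dunfield and Thurston [DT].

**Previous results.** With probability tending to 1, $M(w_n)$ is a rational homology sphere [DT], is hyperbolic, and has splitting distance linear in $n$ [Ma]. It therefore has no incompressible surface of bounded genus [Har].

Surfaces of unbounded genus were controlled in special constructions. Agol [Ag] built non-Haken manifolds of large Heegaard genus and raised the question of the density of non-Haken manifolds. Li [Li] built non-Haken examples of every genus and arbitrarily large distance. Sisto [Si] built Haken homology spheres of any prescribed genus and distance at least 3. Surface bundles whose only incompressible surface is the fiber are known in each genus; see [Ka].

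To my knowledge, the limiting probability of being Haken was not known for any generating set. Dunfield and Thurston note that limiting probabilities could in principle depend on the generators, although those they compute do not. We show that this one does.

**Theorem A.** *Let $g\ge2$, let $\mathcal A_0$ be a finite symmetric generating set of $\mathrm{Mod}$, and let $\rho>0$. There is a finite symmetric set $\mathcal A\supset\mathcal A_0$ such that, for every $n\geq1$, the following hold with probability at least $1-\rho^n$.*

1. *Every isometric action of $\pi_1M(w_n)$ on an $\mathbb R$-tree has a fixed point. In particular, $M(w_n)$ is not Haken.*
2. *Every closed connected orientable incompressible surface in the mapping torus of $w_n$ is isotopic to the fiber.*

**Theorem B.** *For every $g\ge2$ and every such $\mathcal A_0$, there is a finite symmetric set $\mathcal A\supset\mathcal A_0$ for which $M(w_n)$ is Haken with probability tending to 1.*

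**Theorem C.** *Let $g\ge3$, and let $\mathcal A$ be any finite symmetric generating set of the Torelli group. Then $M(w_n)$ is Haken with probability tending to 1. Taking $M(1)=S^3$, random integral homology spheres are Haken.*

We do not determine what happens for a prescribed generating set of $\mathrm{Mod}$, such as the Humphries generators.

Theorem A (§§2–3) rests on a quantitative form, for actions on trees, of Hatcher's boundary-slope argument [Hat]. It follows Agol [Ag] in using large twists along level curves. Theorems B and C (§§4–6) rest on an incompressibility criterion in the spirit of [FHW, Theorem 9]. Its twisting threshold is independent of the number of curves and of the complexity of the surface.

**Notation.** A *curve* is essential, simple and closed. We write $\tau_c$ for the Dehn twist along a curve or multicurve, $d$ for distance in the curve graph, and $d_\gamma$ for annular projection distance. The space of projective measured laminations is $\mathcal{PML}$.

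## 2. Comparing actions on trees

An *action* $T$ is an isometric action of $\pi=\pi_1S$ on an $\mathbb R$-tree, up to isomorphism. Its translation length function is $\ell_T$. For $\varphi\in\mathrm{Mod}$, the pulled-back action $T\varphi$ satisfies $\ell_{T\varphi}(c)=\ell_T(\varphi c)$. An element or subgroup is *elliptic* if it fixes a point, and $T$ is *trivial* if $\pi$ is elliptic.

We use these standard facts [CM].

* Finitely many pairwise intersecting subtrees have a common point.
* If the characteristic sets (axes or fixed sets) of $x,y$ are at distance $D$, then $\ell_T(xy)\ge2D$. So if $x,y,xy$ are elliptic, then $x,y$ have a common fixed point.
* The projectivized space of length functions of nontrivial actions is compact.

Fix generators $e_i$ of $\pi$, and let $\|T\|$ be the maximum of all $\ell_T(e_i)$ and $\ell_T(e_ie_j)$. By the first two facts we can choose a point $x_T$ moved at most $2\|T\|$ by every $e_i$. Thus $\|T\|=0$ exactly when $T$ is trivial, and $\|T\varphi\|\le C_\varphi\|T\|$. Compactness gives:

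$(*)$ *If finitely many curves $c_j$ are simultaneously elliptic only in trivial actions, then $\|T\|\le C\max_j\ell_T(c_j)$ for some $C$ and all $T$.*

**Lemma 2.1.** *There are a constant $C_0$ and an antisymmetric real function $\Omega$ on pairs of actions, with $|\Omega(T,T')|\le C_0\|T\|\|T'\|$, such that:*

(a) *For each curve $c$, the pairs $(T,a)$ with $a\in\mathbb Z$ can be finitely colored so that pairs of the same color satisfy*
$$\Omega(T\tau_c^a,T'\tau_c^{a'})-\Omega(T,T')=(a-a')\,\ell_T(c)\,\ell_{T'}(c).$$

(b) *For each pants decomposition $P$, the actions in which all curves of $P$ are elliptic can be finitely colored so that $\Omega(T,T')=0$ for actions of the same color.*

*Proof.* Suppose a set is mapped to two trees, inducing pseudometrics $D,D'$. Define an alternating cochain
$$\omega(x,y,z)=\det\begin{pmatrix}1&1&1\\ D(x,y)&D(y,z)&D(z,x)\\ D'(x,y)&D'(y,z)&D'(z,x)\end{pmatrix}.$$
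For four points, let $A_1,A_2,A_3$ be the three sums of $D$-lengths of opposite edges, and define $A_i'$ likewise. Expanding shows that the coboundary of $\omega$ is, up to sign, the determinant with rows $(1,1,1)$, $(A_i)$ and $(A_i')$. In a tree, two of the $A_i$ are equal. If the corresponding two $A_i'$ are also equal, the coboundary vanishes.

Fix a one-vertex fundamental cycle $z$ of $S$. Map the lifts of its vertex equivariantly to the orbits of $x_T$ and $x_{T'}$. Put $\Omega(T,T')=\pm\frac12\omega(z)$, with the sign fixed below. Antisymmetry and the bound are immediate.

(a) Let $N$ be the exterior of $c\times\{\frac12\}$ in $S\times[0,1]$. Let $\mu,\lambda$ be the meridian and surface-framed longitude. Triangulate the boundary torus with one vertex and edges $\lambda,\mu,\lambda+\mu$. Fix a singular 3-chain in $N$ whose boundary is the fundamental cycle of $\partial N$ formed by these two triangles and two copies of $z$.

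With a suitable orientation convention, filling along $\mu+a\lambda$ realizes $\tau_c^a$. So $(T,a)$ gives an action of $\pi_1N$ restricting to $T$ and $T\tau_c^a$ at the two ends, in which $\mu$ acts as $\lambda^{-a}$. Map the lifts of the vertices of our chain equivariantly to the tree. Use $x_T$ and $x_{T\tau_c^a}$ at the ends, a point in the characteristic set of $\lambda$ for the torus vertex, and arbitrary points otherwise.

The color of $(T,a)$ records whether $a>0$ and, for each tetrahedron, two equal sums $A_i$. For two pairs of the same color, $\omega$ vanishes on the boundary of the chain. The torus edges have $D$-lengths $(1,|a|,|a-1|)\,\ell_T(c)$. Hence each torus triangle contributes $(a'-a)\ell_T(c)\ell_{T'}(c)$, up to a common sign depending only on the orientation convention. Choosing the sign of $\Omega$ accordingly gives (a).

(b) Cut $S$ into pants and annuli along the boundary of a neighborhood of $P$. Triangulate these pieces with all vertices on their boundaries. Each pants group is elliptic, so we can send all vertices of each lifted pair of pants to a single point, equivariantly. Every triangle then has two vertices identified by both maps, so $\omega$ vanishes on it. Join this fundamental cycle to $z$ by a fixed 3-chain in $S\times[0,1]$ and color as before. ∎

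Fix curves $c_1,\dots,c_r$. Given $T$ and exponents $a_j$, put
$$\varphi_j=\tau_{c_1}^{a_1}\cdots\tau_{c_j}^{a_j},\qquad m_j=\ell_T(\varphi_{j-1}c_j).$$
Iterating (a) gives a finite coloring of the tuples $(T,a_1,\dots,a_r)$ such that tuples of the same color satisfy
$$\Omega(T\varphi_r,T'\varphi_r')-\Omega(T,T')=\sum_j(a_j-a_j')\,m_jm_j'.\tag{1}$$
The number of colors depends only on the curves.

**Lemma 2.2.** *There are curves $c_1,\dots,c_r$ such that, for all exponents and every nontrivial $T$, some $m_j$ is positive.*

*Proof.* Call a sequence of curves in a connected essential subsurface $Z$ *blocking for $Z$* if, for all exponents and all $T$, the vanishing of all $m_j$ forces $\pi_1Z$ to be elliptic. We construct such sequences by induction on genus and then on the number of boundary components. For an annulus, use its core.

Suppose $Z$ is planar with $k+2\geq3$ boundary loops satisfying $yx_1\cdots x_ky'=1$. Take a blocking sequence for the subsurface $Z_1$ with group $\langle x_1,\dots,x_k\rangle$. Follow it by the pairwise disjoint curves $yp_i$, where $p_i=x_1\cdots x_i$ and $0\le i\le k$.

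Suppose all $m_j$ vanish, and let $\varphi$ be the product of the twists in the first part. It preserves $Z_1$ and $Z$. So in $T\varphi$, the group $\pi_1Z_1$ and all the $yp_i$ are elliptic. The fixed sets of $y,p_1,\dots,p_k$ therefore meet pairwise, and $\pi_1Z$ is elliptic.

If $Z$ has positive genus, choose curves $a,b\subset Z$ meeting once, with regular neighborhood $Y$. Concatenate blocking sequences for $Z-a$ and $Z-b$. As before, we reduce to an action in which both subsurface groups are elliptic. With a basepoint on $\partial Y$, write $\pi_1Z=\langle K,a,b\rangle$, where $K=\pi_1(Z-Y)$. Then $\langle K,a\rangle$ fixes a point $p$, and $\langle K,b\rangle$ fixes a point $p'$.

If $\mathrm{Fix}(a)$ and $\mathrm{Fix}(b)$ were disjoint, so would be $\mathrm{Fix}(a)$ and $b\,\mathrm{Fix}(a)$. Then $[a,b]$ would not be elliptic, although it is conjugate into $K$. So $a,b$ fix a common point $q$. The median of $p,p',q$ is fixed by $K$, $a$ and $b$. ∎

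Fix such a sequence, and write $\Pi(a)=\tau_{c_1}^a\cdots\tau_{c_r}^a$. Fix a pants decomposition $P$, and let $\ell_T(P)$ be the largest length of a component.

**Lemma 2.3.** *There is $\theta\in\mathrm{Mod}$ with the following property. For every $\varepsilon>0$ and all sufficiently large $A$, the classes $\alpha=\tau_P^A$ and $\beta=\theta\tau_P^A$ satisfy*
$$\|T\alpha\|\le\varepsilon\max(\|T\|,\|T\alpha\beta\|)\quad\text{for every }T.$$

*Proof.* First we find $\theta$ such that $\ell_T(P)=\ell_T(\theta P)=0$ only for trivial $T$. Suppose no $\Pi(a)$ works, and choose a nontrivial counterexample $T_a$ for each $a$. By pigeonhole there are $a\ne a'$ having the same color in (1), the same colors in Lemma 2.1(b) at both ends, and a common index with $m_j,m_j'>0$. The left side of (1) then vanishes, while the right side does not. So $\theta$ exists.

Next, given $\eta>0$, all sufficiently large $A$ satisfy
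$$\ell_T(P)\le\eta\max(\|T\|,\|T\tau_P^A\|)\quad\text{for every }T.\tag{2}$$
Otherwise there are counterexamples $(T,A)$ and $(T',A')$ of the same color, with the same longest component of $P$, and with $|A-A'|>2C_0\eta^{-2}$. Applying (1) to the components of $P$ gives the contradiction
$$|A-A'|\,\ell_T(P)\ell_{T'}(P)\le2C_0\eta^{-2}\ell_T(P)\ell_{T'}(P).$$

By $(*)$ and (2),
$$\|T\alpha\|\le C\max(\ell_T(P),\ell_{T\alpha\theta}(P))\le C\eta\max(\|T\|,\|T\alpha\|,\|T\alpha\theta\|,\|T\alpha\beta\|).$$
Since $\|T\alpha\theta\|\le C_\theta\|T\alpha\|$, taking $\eta$ small proves the lemma. ∎

## 3. Proof of Theorem A

Let $N$ be large. By Lemma 2.2 and $(*)$, there is $\kappa=\kappa(N)>0$ such that, for $1\le a\le N$, the lengths along $\Pi(a)$ satisfy
$$\max_jm_j\ge\kappa\max(\|T\|,\|T\Pi(a)\|).\tag{3}$$
Define *special letters*
$$u(a,b)^{\pm1},\qquad u(a,b)=\Pi(a)\,\alpha\beta\,\Pi(b),\qquad1\le a,b\le N.$$
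Let $\mathcal A$ consist of $\mathcal A_0$ and the elements represented by special letters.

When an action $T$ is pulled back along a special letter $s$, let $T^{\rm mid}$ be the action reached between the factors $\alpha^{\pm1}$ and $\beta^{\pm1}$. By Lemma 2.3 we can choose $A$, depending on $N$, so that always
$$C_0\|T^{\rm mid}\|^2\le\tfrac13\kappa^2\max(\|T\|,\|Ts\|)^2.\tag{4}$$

Call a word $s_1\cdots s_n$ *bad* if one of the two conclusions fails. We count the two kinds separately. Each bad word has a nontrivial *witness* action $T$, as follows.

* If conclusion 1 fails, pull back the offending action to $\pi$. Fix pants decompositions $P_\pm$ made of curves in $\mathcal D_\pm$. Then $P_-$ is elliptic in $T$, and $P_+$ is elliptic in $Tw_n$.
* If conclusion 2 fails for a surface $F$, restrict the action on its dual tree to $\pi$. Then $Tw_n\cong T$. If the normal subgroup $\pi$ were elliptic, it would fix this minimal tree pointwise and so lie in $\pi_1F$. This forces $\pi=\pi_1F$, making $F$ isotopic to the fiber. So $T$ is nontrivial.

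Choose a witness for each bad word, and put $T_t=Tw_t$. Call step $t$ *descending* if $\|T_{t-1}\|\ge\|T_t\|$, and *ascending* otherwise. The *pattern* of the word records:

* each letter, omitting the parameters $a,b$ of special letters;
* the colors of Lemma 2.1(a) along the word, writing $\theta$ and the elements of $\mathcal A_0$ as fixed products of twists;
* for the first kind of bad word, the colors of Lemma 2.1(b) at both ends;
* which steps descend, and an index attaining the maximum in (3) for each factor $\Pi^{\pm1}$.

There are at most $C^n$ patterns, where **$C$ is independent of $N$ and $A$**.

Fix a pattern with $k$ special letters. Suppose at least $k/2$ of them descend; otherwise read the word backwards.

*Claim.* Among bad words with this pattern, the parameters of the first $\Pi$-factors of the descending special letters are determined by the other parameters.

Take two such words agreeing in all the other parameters, and put $J_t=\Omega(T_t,T_t')$. For the first kind of bad word, $J_0=J_n=0$. For the second kind, $J_0=J_n$ as well.

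If the words agree at step $t$, then $J_t=J_{t-1}$ by (1). If they differ there, put $Q=\kappa^2\|T_{t-1}\|\|T_{t-1}'\|>0$. All terms in (1) have the same sign, so (3) gives $|J_t-J_{t-1}|\ge Q$. The letters agree after their first factors, so $J_t$ equals $\Omega$ of the two middle actions. Thus $|J_t|\le Q/3$ by (4), and $|J_t|<|J_{t-1}|$. Since $|J_0|=|J_n|$, the words cannot differ. This proves the claim.

Each pattern therefore accounts for at most $N^{2k-k/2}\le N^{3n/2}$ bad words.

Finally we bound $|\mathcal A|$ below. Fix a nontrivial $T$. Suppose $u(a,b)=u(a',b')$ in $\mathrm{Mod}$, and that these one-letter words have the same pattern starting from $T$. Then $J_0=J_1=0$ by antisymmetry. If the step descends and $a\neq a'$, then $|\Omega|$ of the middle actions is both at least $Q$ and at most $Q/3$. So $a=a'$, and then $b=b'$ by (1) and (3). The ascending case is symmetric. Hence $|\mathcal A|\ge N^2/C$.

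The probability of failure is thus at most $2(C^2N^{-1/2})^n$. This is at most $\rho^n$ for all $n\geq1$ once $N$ is large. ∎

## 4. A uniform incompressibility criterion

A *separating system* is a multicurve $\Gamma$ of $2g-3$ separating curves cutting $S$ into one-holed tori $Y_1,\dots,Y_g$ and $g-2$ pairs of pants. A *trace* for $\Gamma$ is a nonempty multicurve consisting, in each $Y_i$, of zero or more parallel copies of one nonseparating curve.

Let $S_1,\dots,S_k$ be parallel copies of a Heegaard surface of $M$. These *levels* cut $M$ into *pieces*: two handlebodies and some products. Let $F$ be a closed two-sided surface meeting $S_j$ transversely in a trace $c_j$ for a separating system $\Gamma_j$.

For a piece $W$, let $X$ be $W$ cut along $F$. Divide $\partial X$ into three kinds of *cells*:

* *$F$-cells*, the components of the two copies of $F\cap W$;
* *bands*, thin annular neighborhoods of the curves of the $\Gamma_j$;
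* *plain cells*, the remaining components. These are pants, one-holed tori, or annuli between parallel trace curves.

The *sides* of a properly embedded surface $E\subset X$ are the components of the intersections of $\partial E$ with cells. Their number is $s(E)$. Sides in bands are *corners*. In this section, lifts are to the universal cover of the relevant component of $X$.

Call $W$ *$C$-admissible* if the following hold.

**(H1)** The surfaces $F\cap W$ and $S_j-c_j$, for $S_j\subset\partial W$, are $\pi_1$-injective in $W$. No disk in $X$ is bounded by a spanning arc of an annular plain cell together with an arc in an $F$-cell.

**(H2)** A nontrivial deck transformation preserving a lifted band preserves no lifted cell except that band and its two neighbors.

**(H3)** For each level $S_j\subset\partial W$ there are a *test curve* $x\subset S_j$, in minimal position with $\Gamma_j\cup c_j$, and a nonempty properly embedded union $E\subset X$ of disks and $\pi_1$-injective annuli, such that:

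* $\partial E$ meets the levels in a union of components of $x-c_j$;
* $E$ has at least $s(E)/C$ corners in each band of $\Gamma_j$;
* no lift of a component of $E$ has two corners in the same lifted band.

Condition (H2) plays the role of "not parallel into $F$" in [FHW].

**Proposition 4.1.** *There is $K=K(C,g)$ with the following property. Suppose all pieces are $C$-admissible, and the test curves $x_j^\pm$ from the two sides of $S_j$ satisfy $d_\gamma(x_j^-,x_j^+)\ge K$ for all $j$ and all $\gamma\in\Gamma_j$. Then $F$ has no compressing disk.*

*Proof.* Let $\mathcal L=\bigcup\Gamma_j$. Suppose there is a compressing disk $D$. Choose it to minimize first $p=|D\cap\mathcal L|$, and then the number of components of its intersection with the levels.

*Step 1: polygons.* By (H1) and innermost-disk surgery, $D$ meets the levels only in arcs. By outermost-arc surgery these arcs are essential in $S_j-c_j$. Neither surgery increases $p$. The arcs meet $\Gamma_j$ minimally, by minimality of $p$. There is at least one arc, by (H1). The arcs cut $D$ into *polygons*.

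Every outermost arc meets $\mathcal L$. Otherwise it lies in a plain cell, which by (H1) is a pair of pants bounded by two trace curves and a band. The arc, together with the trace curves it touches, is homotopic into one $F$-cell. The core of the band is homotopic, within the pants, into that same graph. This contradicts (H2).

Thus $p\ge1$, and the tree dual to the arcs has at most $2p$ leaves. There are $2p$ corners in all. A polygon of valence $e$ with $q$ corners has $2e+2q$ sides. In a tree, the sum of $e-2$ over the nonleaf vertices is less than the number of leaves. So the polygons with corners, of which there are at most $2p$, have total valence at most $6p$. Hence
$$\sum_{\Delta\text{ with a corner}}s(\Delta)\le16p.\tag{5}$$

*Step 2: no lifted polygon has two corners in one lifted band.* The punctured disk $D-N(\mathcal L)$ is incompressible in $M-N(\mathcal L)$ cut along $F$, since a compression would reduce $p$. By the loop theorem it is $\pi_1$-injective. Two corners in one lifted band would give an arc between distinct punctures that is homotopic into $\partial N(\mathcal L)$. Loops around those punctures, joined by this arc, would then commute. This is impossible in the fundamental group of a punctured disk.

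*Step 3: normal position.* Give each nonannular plain cell a hyperbolic metric with geodesic boundary. Isotope $D$, the test curves and the test surfaces, preserving cells, as follows. Their arcs in these cells become small pushoffs of geodesics orthogonal to the boundary, with pushoffs of the same geodesic disjoint. Their corners become straight in flat coordinates $(\mathbb R/\mathbb Z)\times[0,1]$ on the bands. Two lifted corners then meet at most once.

Suppose $\sigma$ generates the stabilizer of a boundary line of a lifted nonannular plain cell, and $b,e$ are lifted sides in that cell. Then
$$b\text{ crosses }\sigma^ie\text{ for at most three integers }i.\tag{6}$$
Indeed, doubling the cell extends each underlying geodesic to a simple closed geodesic. Its lift is either perpendicular to the boundary line, or disjoint from that line and from its own $\sigma$-translates. Its projection to the line therefore has length at most one period.

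Slopes of disjoint corners differ by at most 1. Also, $d_\gamma(x_j^-,x_j^+)$ agrees, up to a universal additive constant, with the difference of the slopes of the two test curves. This is the usual comparison of Dehn–Thurston twisting with annular projection. So for every $\gamma\subset\mathcal L$ we can select one side of its level such that, in the band of $\gamma$, every corner of $D$ meets every corner of that side's test surface at least $K'=K/2-O(1)$ times.

*Step 4: counting arcs.* We use a parallel-arcs argument in the manner of Gordon and Litherland [GL]. Fix $\gamma$, the selected test surface $E$, and a polygon $\Delta$ on the selected side with $q_\gamma(\Delta)$ corners at $\gamma$. Make $\Delta$ and $E$ transverse.

Each point of $\partial\Delta\cap\partial E$ in the band starts an oriented arc of $\Delta\cap E$. Its *type* is its pair of homotopy classes in $\Delta$ and in $E$, with endpoints kept in their sides. Disjoint arcs in a disk or annulus with $s$ sides fall into at most $3s$ unoriented classes. So there are at most $36s(\Delta)s(E)$ types.

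Lift all arcs of one type to a single lift $\widetilde\Delta$. They start in one lifted band $\widetilde A$, with stabilizer $\langle\sigma\rangle$. They end on one side $b$ of $\widetilde\Delta$, lying in a lifted cell $G$. Since their types in $E$ agree, they run from $\sigma^ie_0$ to $\sigma^ie$ for fixed sides $e_0,e$ of a lifted component of $E$. Different arcs have different $i$, because lifted corners meet at most once.

If there are two such arcs, a nontrivial power of $\sigma$ preserves $G$. By (H2), $G$ is $\widetilde A$ or a neighbor. If $G=\widetilde A$, then Step 2 and (H3) put both endpoints of an arc at the unique intersection of two corners, which is absurd. So $G$ is a neighbor, and (6) allows at most three arcs.

Consequently $K'q_\gamma(\Delta)\,s(E)/C\le108\,s(\Delta)s(E)$. Sum over $\gamma$ and over the polygons on its selected side. Each piece meets at most $4g-6$ bands, so (5) gives
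$$K'p\le108\,C(4g-6)\cdot16p.$$
This is false for large $K$. ∎

## 5. Admissible pieces

For nonzero $v\in H^1(S;\mathbb Z)$, let $c(\Gamma,v)$ be the oriented trace dual to $v$, with parallel copies coherently oriented.

Let $x$ be a curve crossing $\Gamma$, with $v(x)=0$, in minimal position with $\Gamma\cup c(\Gamma,v)$. Signed crossings with the trace define a *height* along $x$, up to an additive constant. Each arc of $x\cap Y_i$ crosses the trace always in the same direction. So every lowest component of $x-c(\Gamma,v)$ meets $\Gamma$.

Call $x$ *$C$-good for $(\Gamma,v)$* if every component of $\Gamma$ contains at least a fraction $1/C$ of the lowest points of $x\cap\Gamma$. Call $U\subset\mathcal{PML}$ *$C$-good* if all curves $x\in U$ with $v(x)=0$ are $C$-good. Goodness is unchanged by doubling $v$ or by twisting along $\Gamma$.

**Lemma 5.1.** *Given $\Gamma$, there are classes $z_i\in H_1(Y_i)$, a constant $C$, and a finite family $\mathcal U(\Gamma)$ of nonempty open subsets of $\mathcal{PML}$ such that:*

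(a) *the curves in these sets cross every $\gamma\in\Gamma$ and have bounded diameter for $d_\gamma$;*

(b) *for every $v$, some member is $C$-good for $(\Gamma,v)$;*

(c) *if $v(z_1)=\dots=v(z_{g-1})=0$, every member is $C$-good for both $v$ and $-v$.*

*Proof. Step 1: one good curve.* We build $S$ one handle at a time. Start with the torus $Y_1\cup(\text{disk})$ and a nonseparating curve $\delta_1$ that crosses $Y_1$ once, based in the disk. Record it by the one-letter word $\omega_1=x_1$.

Given $\delta_i$, delete a short arc at its basepoint and attach a handle with feet at the two resulting endpoints. A small disk around the gap, with this handle attached, is $Y_{i+1}$. Let $\delta_{i+1}$ be the boundary of a regular neighborhood of the remaining arc together with the handle. It is separating. Suitably based, its passages through the tori spell
$$\omega_{i+1}=\omega_ix_{i+1}\omega_i^{-1}x_{i+1}^{-1}.$$
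Here $x_i$ is an essential arc of $Y_i$. Let $z_i$ be its homology class when closed up along $\partial Y_i$.

Put $\delta=\delta_g$. Cyclically consecutive letters have different indices, so $\delta$ meets each $\partial Y_i$ minimally. If $g\ge4$, apply a high power of a pseudo-Anosov map of the planar surface $S-\bigcup Y_i$. This makes every arc of $\delta$ in that surface cross all the interior curves of $\Gamma$, without changing heights.

The partial sums of $\omega_g$ in homology lie among the vertices of the cube $\sum_i\{0,z_i\}$. By induction, the path they trace traverses every edge at the vertex $0$. So if all $v(z_i)\ge0$, the lowest points of $\delta\cap\Gamma$ meet every component of $\Gamma$. Homeomorphisms supported in the $Y_i$ reverse the signs of the $z_i$, giving a curve for each of the $2^g$ sign patterns.

If $v(z_i)=0$ for all $i<g$, the height is constant along $\omega_{g-1}$ and along $\omega_{g-1}^{-1}$. Each of our curves then crosses all components of $\Gamma$ at both its lowest and its highest height.

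*Step 2: an open set.* Fix one of these curves $\delta$, and put $\Gamma^+=\tau_\delta^5\Gamma$. Use geodesic representatives for a hyperbolic metric, and call their lifts to $\mathbb H^2$ *lines*. We claim:

$(\dagger)$ *Suppose a geodesic $\lambda$ crosses no $\Gamma^+$-line, but crosses a $\Gamma$-line $\tilde\gamma$. Then some $\delta$-line $\tilde\delta$ crosses $\tilde\gamma$, and $\lambda$ crosses a $\mathrm{Stab}(\tilde\delta)$-translate of every $\Gamma$-line that crosses $\tilde\delta$.*

Let $O$ be a complementary region of the $\delta$-lines whose closure contains $\lambda\cap\tilde\gamma$. Let $\tilde\tau$ be the lift of $\tau_\delta^5$ fixing the limit set of $O$. The geodesic $\lambda_0$ with endpoints $\tilde\tau^{-1}\partial\lambda$ crosses no $\Gamma$-line. Some boundary line $\tilde\delta$ of $O$ must cross both $\lambda$ and $\tilde\gamma$. Otherwise $\partial\lambda_0$ would still link $\partial\tilde\gamma$, because $\tilde\tau$ preserves each complementary interval of the limit set.

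Take any $\Gamma$-line crossing $\tilde\delta$. Parametrize the two arcs of $\partial\mathbb H^2-\partial\tilde\delta$ by $\mathbb R$ so that its translates have endpoints $(i,i)$, $i\in\mathbb Z$. The two coordinates of $\lambda_0$ differ by at most 1. The map $\tilde\tau$ moves one coordinate by less than 1 and the other by more than 4. So an integer lies strictly between the coordinates of $\lambda$. This proves $(\dagger)$.

If curves converge to $[\Gamma^+]$ in $\mathcal{PML}$, no limit of their lifts crosses a $\Gamma^+$-line. No such limit is a $\Gamma$-line, since every component of $\Gamma$ crosses $\Gamma^+$. The conclusion of $(\dagger)$ involves finitely many transverse crossings, so it is an open condition. By compactness there are $R$ and a neighborhood $U$ of $[\Gamma^+]$ such that, for all curves $x\in U$:

* $x$ crosses every component of $\Gamma$, at angles bounded away from zero;
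* the conclusion of $(\dagger)$ holds at each crossing of a lift of $x$ with a $\Gamma$-line, using only crossings within distance $R$ along that lift.

The first property gives (a).

Now suppose $v(x)=0$, and that the lowest points of $\delta\cap\Gamma$ meet every component. Heights of $\Gamma$-lines are invariant under $\mathrm{Stab}(\tilde\delta)$, as $v(\delta)=0$. Apply the second property at a lowest point of $x\cap\Gamma$. Within distance $R$, the curve $x$ crosses every component of $\Gamma$ at no greater height, and hence at a lowest point. An arc of length $2R$ has boundedly many crossings with $\Gamma$. So $x$ is $C$-good, with $C$ independent of $x$ and $v$. The $2^g$ sets $U$ now satisfy (b) and (c). ∎

We use three kinds of pieces. In each, the surface is two-sided, has no disk or sphere components, and is zero in $H_2(W,\partial W;\mathbb Z/2)$.

**Lemma 5.2 (transport).** *Let $c=c(\Gamma,2v)$ and $c'=c(\Gamma',2v)$. Suppose each component of $c'$ is $C$-good for $(\Gamma,v)$, and each component of $c$ is $C$-good for $(\Gamma',-v)$. Then some surface bounded by $c\times0\cup c'\times1$ makes $S\times[0,1]$ a $5C$-admissible piece. The test curve is a component of $c'$ at the bottom, and a component of $c$ at the top.*

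*Proof.* Components of $c'$ cross $\Gamma$, so $c$ and $c'$ share no component. Put all curves in minimal position. Let $\widehat S$ be the possibly disconnected $\mathbb Z$-cover defined by $2v$. Signed crossings with lifts of $c,c'$ define integer functions $h,h'$ on their complements, each increased by 1 under the deck generator. Normalize them so that $\min(h-h')=0$.

Choose equivariant smooth functions $f>f'$ with integer parts $h,h'$, whose integer level sets are regular and are the lifts of $c,c'$. To arrange the inequality, keep the fractional part of $f$ above $3/4$ except in a thin collar on the upper side of $c$. Keep that of $f'$ below $1/4$ except in a thin collar on the lower side of $c'$. In these collars $h-h'\ge1$.

Put $f_t=(1-t)f+tf'$, and let the surface be the image of $\{f_t\in\mathbb Z\}$ in $S\times[0,1]$. It is transversely oriented. Since $f_t$ strictly decreases in $t$, the surface is a graph over the essential subsurface $\{f\ge0\ge f'\}$ of $\widehat S$. So it is $\pi_1$-injective. An annular plain cell joins opposite sides of the surface, which gives the rest of (H1).

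The cut-open piece is $X=\{0\le f_t\le1\}$. Up to rounding corners, it is the product of an interval with the essential subsurface $\Sigma=\{f\ge0,\ f'\le1\}$. Its boundary consists of two copies of $\Sigma$:

* the *front*, made of the bottom level $Q=\{0\le f\le1\}$ and $F$-cells;
* the *back*, made of the top level $Q'=\{0\le f'\le1\}$ and $F$-cells.

By the normalization, $Q\cap Q'\neq\emptyset$ in $\widehat S$. The frontier of a component of $Q\cap Q'$ lies in $\{f=1\}\cup\{f'=0\}$. It meets $\{f'=0\}$, for otherwise the component would be a whole component of $Q$ and would touch $\{f=0\}$. Similarly it meets $\{f=1\}$.

So some component $\hat x$ of $\{f'=0\}$ enters $Q$. It lifts a component $x$ of $c'$. Since $f>0$ on $\hat x$, the parts of $\hat x$ in $Q$ are precisely the lowest parts of $x$. By goodness, $\hat x$ crosses every curve of $\Gamma$ in $Q$.

Consider a nontrivial deck transformation preserving a bottom band. Among front cells it preserves only that band and its neighbors, since distinct lifts of closed geodesics have trivially intersecting stabilizers. It acts hyperbolically on the tree dual to $\{f'=0\}$, so it preserves no back cell. This is (H2) at the bottom.

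For (H3), take the vertical annulus $E$ over a pushoff of $\hat x$ into $\{f'<0\}$. Its back boundary is a single side in an $F$-cell. If $x\cap\Gamma$ has $q$ lowest points, then $E$ has $q$ corners and at most $4q+1\le5q$ sides. Each band contains at least $q/C$ corners. Minimal position gives the condition on lifts.

The top is symmetric, using a component of $\{f=1\}$ and its highest parts for $h'$. ∎

The next piece is the building block of Sisto's surfaces [Si]. We identify homology and cohomology by Poincaré duality.

**Lemma 5.3 (exchange).** *Let $a,b$ be disjoint, nonisotopic, nonseparating curves. There are separating systems $\Gamma,\Gamma'$ and a surface in $S\times[0,1]$ with traces $c(\Gamma,2[a])$ and $c(\Gamma',2[b])$, making the piece $C$-admissible for some $C$. The test curves are $b$ at the bottom and $a$ at the top.*

*Proof.* Choose $\Gamma$ with $a\subset Y_1$. After applying a high power of a pseudo-Anosov map of $S-a$, every component of $\Gamma$ crosses $b$. Choose $\Gamma'$ symmetrically. Take the surface
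$$\bigl(\partial N(a)\times[0,\tfrac12]\bigr)\ \cup\ \bigl((S-N(a\cup b))\times\{\tfrac12\}\bigr)\ \cup\ \bigl(\partial N(b)\times[\tfrac12,1]\bigr).$$
It is $\pi_1$-injective. The region below it is a product over $S-N(a)$. Its front contains the bottom bands, and its back consists of $F$-cells and the annular cell $N(b)$.

A spanning arc of a lift of $N(b)$ joins distinct lifted $F$-cells, giving (H1). Since every curve of $\Gamma$ crosses $b$, (H2) follows as in Lemma 5.2. A vertical annulus over a pushoff of $b$ gives (H3). The other region is symmetric. ∎

**Lemma 5.4 (ends).** *Let $H$ be a handlebody bounded by $S$, and let $v\neq0$ vanish on its meridians. Suppose every meridian is $C$-good for both $(\Gamma,v)$ and $(\Gamma,-v)$. Suppose also that a component $c_0$ of $c=c(\Gamma,2v)$ has distance at least 3 from all meridians. Then some surface bounded by $c$ makes $H$ a $4C$-admissible piece, with a meridian as test curve.*

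*Proof.* Since $v$ extends over $H$, the trace bounds a transversely oriented incompressible surface $F$ dual to $2v$, without closed components. The distance assumption makes $S-c_0$ incompressible, so (H1) holds and $F$ has no disk components. Signed crossings with lifts of $F$ extend the height to the universal cover $\widetilde H$.

Choose a meridian disk $V$ whose boundary $x$ minimizes $i(x,\Gamma)$. Put $x$ in minimal position with $c$, and remove circles from $V\cap F$.

No lift of a curve of $\Gamma$ crosses a lift of $V$ twice. Otherwise two consecutive crossings would lie on the same lifted disk. Surgery on $x$ along the intervening arc would give two curves null-homotopic in $H$, each meeting $\Gamma$ fewer times. One of them would be a meridian.

Every region of $V-F$ meets $x$, so $V$ and $x$ have the same lowest height and the same highest height. Let $E$ be the union of the lowest regions. If $x\cap\Gamma$ has $q$ lowest points, then $E$ has $q$ corners and at most $4q$ sides. This gives (H3).

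For (H2), let $\sigma\ne1$ preserve a lift $\tilde\gamma$ of a curve of $\Gamma$. Suppose it also preserves a lifted component $\widetilde F$ bounding the region that contains $\tilde\gamma$. Say the height drops across $\widetilde F$. By goodness, some lift $\widetilde V$ crosses $\tilde\gamma$ at its lowest height, and therefore misses $\widetilde F$. But $\widetilde V$ separates the two ends of $\tilde\gamma$, so it meets every nonempty connected $\sigma$-invariant set. This is a contradiction. If the height rises across $\widetilde F$, use goodness for $-v$ instead.

It remains to consider cells in $S$. The pared manifold $(H,c_0)$ is acylindrical: boundary-compressing an essential annulus would give a meridian within distance 2 of $c_0$. By Thurston's hyperbolization theorem [Mo], $H-c_0$ has a finite-volume hyperbolic structure with totally geodesic boundary. The element $\sigma$ is loxodromic, so it preserves only one boundary plane. Within that plane it preserves only its band and the two neighboring cells. ∎

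## 6. Proofs of Theorems B and C

Transport carries a cohomology class across an arbitrary part of the gluing word. We now change that class at selected places, so that the classes required by the two handlebodies match.

### Moves and gates

There are two kinds of *moves* on primitive classes in $H^1(S;\mathbb Z)$.

* A *flip* applies the involution $J_\Gamma$ that is $-1$ on $H^1(Y_1)$ and $+1$ on the other $H^1(Y_i)$. The traces $c(\Gamma,2v)$ and $c(\Gamma,2J_\Gamma v)$ coincide as unoriented multicurves.
* An *exchange* replaces $\pm[a]$ by $\pm[b]$, for $a,b$ as in Lemma 5.3.

Fix a finite symmetric generating set $\mathcal A_0$ of $\mathrm{Mod}$ and a primitive class $v_*$. Let $|v|$ be the least number of generators needed to carry $v_*$ to $v$.

**Lemma 6.1.** *There are an integer $r$ and a finite set of moves, closed under inversion, such that every primitive $v\ne v_*$ can be carried by at most $r$ of these moves to a class $v'$ with $|v'|<|v|$.*

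*Proof.* The flips generate a noncentral normal subgroup of $\mathrm{Sp}(2g,\mathbb Z)$. Every such subgroup has finite index [Mar]. Choose coset representatives, of word length at most $R$.

If $|v|>R$, take a shortest word carrying $v_*$ to $v$. Write its prefix of length $R+1$ as a product of flips times a coset representative. Undoing these flips decreases $|v|$. Only finitely many prefixes occur.

Each of the finitely many classes with $|v|\le R$ can be carried to $v_*$ by exchanges, because the graph of nonseparating curves is connected. ∎

Fix these moves and their systems. Choose $C$ large enough for all the associated instances of Lemmas 5.1 and 5.3, and put $K=K(5C,g)$.

A *gate* $G$ consists of one of these moves and two open sets $U^-(G),U^+(G)\subset\mathcal{PML}$. An exchange has two systems $\Gamma,\Gamma'$. For a flip put $\Gamma'=\Gamma$. We take all choices
$$U^-\in\tau_\Gamma^{A}\,\mathcal U(\Gamma),\qquad U^+\in\tau_{\Gamma'}^{-A}\,\mathcal U(\Gamma').$$
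By Lemma 5.1(a), we can fix $A$ so large that, for all curves $x^\pm\in U^\pm$ and all $\gamma\in\Gamma$, $\gamma'\in\Gamma'$:

* $d_\gamma(x^-,x^+)\ge K$ for a flip;
* $d_\gamma(x^-,b)\ge K$ and $d_{\gamma'}(a,x^+)\ge K$ for an exchange.

Let $Z(G)$ be the closed, nowhere dense set of laminations having intersection number zero with $\Gamma$ or with $\Gamma'$. Shrink $U^\pm$ so that $U^-,U^+,Z(G)$ are pairwise disjoint. Include also the reverse of each gate, obtained by interchanging its two sides. This gives a finite list of gates.

A gate *carries $v$ to $v'$* if $U^-$ is $C$-good for $(\Gamma,-v)$, $U^+$ is $C$-good for $(\Gamma',v')$, and its move takes $v$ to $v'$. A flip gate is also allowed to leave $v$ unchanged. By Lemma 5.1(b), every application of one of our moves is carried by some gate. Translating a gate by a Torelli element does not change what it carries.

**Proposition 6.2.** *Let $M$ have a Heegaard splitting with meridian sets $\mathcal D,\mathcal D'$. Let $G_1,\dots,G_k$ be $\mathrm{Mod}$-translates of gates, with $G_i$ carrying $v_{i-1}$ to $v_i$. Suppose:*

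1. *The curves in $Z(G_{i+1})$ lie in $U^+(G_i)$, and those in $Z(G_i)$ lie in $U^-(G_{i+1})$.*
2. *We have $\mathcal D\subset U^-(G_1)$, and all curves in $Z(G_1)$ have distance at least 3 from $\mathcal D$.*
3. *The class $v_0$ vanishes on $\mathcal D$, and $U^-(G_1)$ is $C$-good for both $\pm v_0$.*

*Suppose the analogues of 2 and 3 hold for $\mathcal D'$, $U^+(G_k)$ and $v_k$. Then $M$ contains a closed orientable incompressible surface of positive genus.*

*Proof.* Use one level for each flip gate. Use two levels, with the piece of Lemma 5.3 between them, for each exchange gate. Join consecutive gates by Lemma 5.2, and fill the handlebodies by Lemma 5.4.

The unoriented traces match, giving a closed surface $F$. In each piece the complement of $F$ can be two-colored, and these colorings can be matched successively across the levels. So $F$ is two-sided. It is glued along circles from surfaces of nonpositive Euler characteristic, so no component is a sphere. The choice of $A$ lets us apply Proposition 4.1. ∎

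Fix one flip system $\Gamma_*$, with classes $z_i$ from Lemma 5.1. The classes vanishing on the meridians of any handlebody form a direct summand of rank $g$. It contains a primitive $v$ with
$$v(z_1)=\dots=v(z_{g-1})=0.\tag{7}$$
By Lemma 5.1(b,c), some gate for $\Gamma_*$ carries this $v$ to itself and satisfies condition 3. The same holds at the other end. We call these *end gates*.

### Chains

We use the following standard results. Write $(x|y)_o$ for the Gromov product in the curve graph, and fix a base curve $o$.

* The curve graph is hyperbolic, and pseudo-Anosov maps act loxodromically [MM1]. Meridian sets are quasiconvex [MM2].
* Curves converging in the Gromov boundary to a pseudo-Anosov fixed point converge to the corresponding point of $\mathcal{PML}$ [Kl].
* Pseudo-Anosov maps have north–south dynamics on $\mathcal{PML}$. The fixed-point pairs of those in the Torelli group are dense in $\mathcal{PML}^2$ [MP].
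* For simple random walk on $\mathrm{Mod}$ or on the Torelli group, $d(\mathcal D_\pm,w_no)\to\infty$ in probability, and $M(w_n)$ is hyperbolic with probability tending to 1 [Ma].

Write $G<G'$ if $U^+(G)\cup U^-(G')=\mathcal{PML}$. This implies
$$Z(G')\cup U^+(G')\subset U^+(G),\qquad Z(G)\cup U^-(G)\subset U^-(G').$$
In particular, $<$ is transitive. By north–south dynamics, for any $G,G'$ there is a Torelli element $h$ with $G<hG'$.

We can therefore build a *chain* $G_1<\dots<G_q$ of Torelli translates that runs through our list $r$ times. Read in either direction, it has a subsequence carrying any prescribed sequence of at most $r$ of our moves.

Choose a Torelli pseudo-Anosov map $f$ with fixed points $f^-\in U^-(G_1)$ and $f^+\in U^+(G_q)$. There is $R$ such that, for every curve $x$,
$$(x|f^\pm)_o\ge R\quad\Longrightarrow\quad x\in U^\pm(G_i)\text{ for all }i.\tag{8}$$

### Proof of Theorem B

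Choose a small $\varepsilon>0$, and then $N$ with $(|\mathcal A_0|+2)/2N<\varepsilon$. Choose Torelli elements $h_1,\dots,h_N$ such that the $2N$ points $h_if^\pm$ are distinct. Finally choose $m$ very large, and put
$$u_i=h_if^{2m}h_i^{-1},\qquad\mathcal A=\mathcal A_0\cup\{u_i^{\pm1}\},\qquad L=d(o,f^{2m}o).$$
Call the $u_i^{\pm1}$ *special*. They act trivially on homology. In the geometric estimates below, $O(1)$ is independent of $m$, $n$ and the word.

*Step 1: most times are usable.* We use an elementary variant of pivotal times; compare [Go]. Distinct special letters satisfy $(uo|u'o)_o=O(1)$. So there is $B=O(1)$ such that, for any curve $y$, at most one special $u$ has $(y|uo)_o>B$. Call time $t$ *straight* if $s_t$ is special and
$$(o|w_to)_{w_{t-1}o}\le B,\qquad(w_{t-1}o|w_no)_{w_to}\le B.\tag{9}$$
Given the earlier letters, at most one special letter violates the first inequality. Given the later letters, at most one violates the second. Apply Azuma's inequality forwards and backwards. With probability tending to 1, at most $\varepsilon n$ times are not straight.

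At a straight time with $s_t=u_i^{\pm1}$, put $\psi_t=w_{t-1}h_if^{\pm m}$. A geodesic $[o,w_no]$ passes within $O(1)$ of $w_{t-1}o$, $\psi_to$ and $w_to$, in that order. The two gaps have length $L/2+O(1)$. Thus $d(o,w_to)$ increases by at least $L/2$ at a straight time. It decreases by at most $2L$ at any time.

Call $t$ *pivotal* if, in every interval of times containing $t$, at most one tenth are not straight. The nonpivotal times are covered by intervals violating this bound, and a minimal subcover has multiplicity at most two. So there are at most $20\varepsilon n$ nonpivotal times.

Pivotal times are straight. If $t<t'$ are pivotal, at most one fifth of the times strictly between them are not straight. Hence $d(o,w_{t'-1}o)\ge d(o,w_to)$. The segments belonging to pivotal times therefore occur in order along $[o,w_no]$, up to $O(1)$.

Call a pivotal time *usable* if $w_to$ has distance at least $3L$ from both $\mathcal D_-$ and $w_n\mathcal D_+$. By Maher's theorem, applied forwards and backwards, the expected number of times failing this distance condition is $o(n)$. So, with probability tending to 1, the number $b$ of unusable times is at most $21\varepsilon n$. Assume this from now on.

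*Step 2: the gates are correctly placed.* At each usable time $t$, place the $\psi_t$-translate of the chain, reversed if $s_t=u_i^{-1}$. All curves in its sets $Z(G)$ lie within $O(1)$ of $\psi_to$.

If $x$ is such a curve from a later usable time, Step 1 gives
$$(x|w_to)_{\psi_to}\ge L/2-O(1).$$
The same holds for $x=w_no$. It then holds for every $x\in w_n\mathcal D_+$, by quasiconvexity and the distance condition. Since $\psi_t^{-1}w_to=f^{\pm m}h_i^{-1}o$, (8) shows that, for large $m$, these curves lie in $U^+$ of every gate placed at time $t$. Symmetrically, curves from earlier usable times and curves in $\mathcal D_-$ lie in every $U^-$.

Thus any nonempty subsequence of the placed gates satisfies conditions 1 and 2 of Proposition 6.2, at both ends.

*Step 3: matching the classes.* At the first usable time $t_1$, use an end gate. Its class $v$ vanishes on $\mathcal D_-$, and $w_{t_1}^*v$ satisfies (7). At most $b$ letters act nontrivially on homology. By Cramer's rule, we can choose $v$ so that the entries of $w_{t_1}^*v$ are at most exponential in $1+b$.

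By the Euclidean algorithm, a primitive vector is the image of $v_*$ under an integral symplectic matrix with polynomially bounded entries. For $g\ge2$, word length in $\mathrm{Sp}(2g,\mathbb Z)$ is $O(1+\log\|\cdot\|)$ [LMR]. Hence
$$|w_{t_1}^*v|\le C_1(1+b),$$
where $C_1$ is independent of $\varepsilon$, $N$ and $m$.

Proceed forwards. Let $v_t$ be the class after time $t$, and put $e_t=|w_t^*v_t|$. At an unusable time leave the class unchanged, so that $e_t\le e_{t-1}+1$. At a usable time, $\psi_t$, $w_{t-1}$ and $w_t$ act identically on homology. If $e_{t-1}>0$, use Lemma 6.1 to select gates from that chain making $e_t<e_{t-1}$. If $e_{t-1}=0$, select none.

There are at most $e_{t_1}+b$ decreases. So $v_t$ is defined and $w_t^*v_t=v_*$ for all but at most $3b+1+C_1(1+b)$ times. For small $\varepsilon$ and large $n$, this number is less than $n/2$.

Run the same procedure backwards from an end gate at the last usable time. For some $t$, both procedures produce the class whose pullback by $w_t$ is $v_*$. Use the forward selection through time $t$, and the backward selection afterwards. Proposition 6.2 gives an incompressible surface. Since $M(w_n)$ is hyperbolic with probability tending to 1, Theorem B follows. ∎

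### Proof of Theorem C

All $w_t$ now act trivially on homology. So the two end classes satisfying (7) can be fixed in advance. Increase $r$ so that a single chain contains both end gates and, between them, gates carrying one end class to the other. By Step 2 above, it suffices to find one occurrence of a special element satisfying (9) and the distance condition.

Construct $u_1^{\pm1},u_2^{\pm1}$ as before, with $m$ large. Each has an expression of even length in $\mathcal A$. Inserting cancelling pairs, represent all four by words of a common length $k$. Divide the walk into blocks of length $k$ and a remainder. A block spells any given one of these words with probability $p=|\mathcal A|^{-k}$.

With probability tending to 1, a fraction $4p+o(1)$ of the blocks spell one of the four words. As in Step 1, a fraction at most $p+o(1)$ do so while violating the first inequality of (9), applied to the endpoints of the block. The same bound holds for the second inequality. By Maher's theorem, only a fraction $o(1)$ violate the distance condition. So a suitable block exists, and Proposition 6.2 applies. ∎

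## References

[Ag] I. Agol, *Small 3-manifolds of large genus*, Geom. Dedicata 102 (2003).

[CM] M. Culler and J. Morgan, *Group actions on $\mathbb R$-trees*, Proc. London Math. Soc. 55 (1987).

[DT] N. Dunfield and W. Thurston, *Finite covers of random 3-manifolds*, Invent. Math. 166 (2006).

[FHW] M. Freedman, H. Howards and Y.-Q. Wu, *Extension of incompressible surfaces on the boundary of 3-manifolds*, arXiv preprint (1997).

[GL] C. Gordon and R. Litherland, *Incompressible planar surfaces in 3-manifolds*, Topology Appl. 18 (1984).

[Go] S. Gouëzel, *Exponential bounds for random walks on hyperbolic spaces without moment conditions*, Tunis. J. Math. 4 (2022).

[Har] K. Hartshorn, *Heegaard splittings of Haken manifolds have bounded distance*, Pacific J. Math. 204 (2002).

[Hat] A. Hatcher, *On the boundary curves of incompressible surfaces*, Pacific J. Math. 99 (1982).

[Ka] E. Kalfagianni, *Torsion in skein modules and shared knot surgeries*, arXiv:2608.12668.

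[Kl] E. Klarreich, *The boundary at infinity of the curve complex and the relative Teichmüller space*, Groups Geom. Dyn. 16 (2022).

[Li] T. Li, *Small 3-manifolds with large Heegaard distance*, arXiv:1211.3064.

[LMR] A. Lubotzky, S. Mozes and M. S. Raghunathan, *The word and Riemannian metrics on lattices of semisimple groups*, Publ. Math. IHÉS 91 (2000).

[Ma] J. Maher, *Random Heegaard splittings*, J. Topol. 3 (2010).

[Mar] G. Margulis, *Discrete Subgroups of Semisimple Lie Groups*, Springer, 1991.

[MM1] H. Masur and Y. Minsky, *Geometry of the complex of curves I: hyperbolicity*, Invent. Math. 138 (1999).

[MM2] H. Masur and Y. Minsky, *Quasiconvexity in the curve complex*, Contemp. Math. 355 (2004).

[Mo] J. Morgan, *On Thurston's uniformization theorem for three-dimensional manifolds*, in The Smith Conjecture, Academic Press, 1984.

[MP] J. McCarthy and A. Papadopoulos, *Dynamics on Thurston's sphere of projective measured foliations*, Comment. Math. Helv. 64 (1989).

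[Si] A. Sisto, *Many Haken Heegaard splittings*, arXiv:1611.00066.
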